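\documentclass[12pt,leqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{definition}{Definition}
\newtheorem{fact}{Fact}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem*{repCov}{Theorem \ref{th:Cov}}
\newtheorem*{repCLT}{Theorem \ref{th:CLT}}
\newtheorem*{repPerm}{Corollary \ref{cor:Perm}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\eqdef}{\triangleq}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Gaussian Fluctuations of Restricted Permutations]{Gaussian Fluctuations of Restricted Permutations and Dimers in Dimension Five and Higher}
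\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}\textbf{Abstract}\end{center}

A permutation of $\Z^d$ which moves every point to a neighbour is the same as a pair of dimer coverings of $\Z^d$. For $d\geq 3$ the dimer model has no known exact solution, and it is predicted to be in a Coulomb phase. We prove this prediction for all $d\geq 5$, for the measures of maximal entropy obtained as limits of the monomer-dimer model. The dimer current and the displacement field of the permutation converge to divergence-free white noise, and their spectral density is asymptotically dipolar, with a power saving in the error. The proof combines a correlation inequality for paths, a diffusive bound obtained by rewiring paths, and a Riccati equation in the monomer activity.

\section{Introduction}

This paper concerns the large-scale behaviour of a typical permutation with restricted movement. For a finite $A\subseteq\Z^d$, let $\Omega(A)$ be the set of permutations $\pi$ of $\Z^d$ with $\pi(x)-x\in A$ for all $x$. These subshifts of finite type were introduced by Schmidt and Strasser \cite{SchStr}. Elimelech \cite{Eli} showed that the restricted permutations of an undirected bipartite graph are the pairs of its perfect matchings. In particular, for $A_+\eqdef\{\pm e_1,\dots,\pm e_d\}$, the system $\Omega(A_+)$ is the double dimer model on $\Z^d$. When $d=2$ this gives access to determinantal formulas. They yield the entropy \cite{Eli}, and they show that the fluctuations of the height function converge to the Gaussian free field \cite{Ken}. The latter result has been extended to small non-planar perturbations \cite{GRT}.

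When $d\geq3$ there is neither a determinant nor a height function. A matching $M$ still defines a \emph{current}
\[ J_i(x)\eqdef(-1)^{x_1+\dots+x_d}\Big(\mathbf 1\big[\{x,x+e_i\}\in M\big]-\P\big(\{x,x+e_i\}\in M\big)\Big),\]
which is divergence-free when $M$ is perfect. Huse, Krauth, Moessner and Sondhi \cite{HKMS} predicted that on large scales $J$ is a white noise conditioned to be divergence-free. This is called a Coulomb phase. On the rigorous side, Chandgotia, Sheffield and Wolfram \cite{CSW} proved a large deviation principle for $J$ when $d=3$. Reflection positivity has given long-range order of monomers and macroscopic loops \cite{SalSei,Tag,QuiTag,KTW}. These works do not identify the fluctuations of $J$, and we know of no published result which does so on $\Z^d$ for any $d\geq 3$.

Let $\mu_z$ be the monomer-dimer measure on $\Z^d$, in which each uncovered vertex has weight $z>0$. A \emph{dimer state} is any weak limit point of $\mu_z$ as $z\to0$. By upper semicontinuity of entropy, a dimer state is a measure of maximal entropy on perfect matchings. Our first result gives its covariance.

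\begin{repCov}
Let $d\geq5$. There are $\sigma,\delta>0$, depending only on $d$, such that in every dimer state $J$ has a bounded spectral density $\widehat C$, and as $k\to 0$,
\[ \widehat C_{ij}(k)=\sigma\Big(\delta_{ij}-\frac{k_ik_j}{|k|^2}\Big)+O(|k|^\delta).\]
\end{repCov}

Let $\Pi$ be the orthogonal projection of $L^2(\R^d,\R^d)$ onto the divergence-free fields.

\begin{repCLT}
Let $d\geq 5$ and $\mathbf f\in C_c^\infty(\R^d,\R^d)$. In every dimer state, as $L\to\infty$,
\[ L^{-d/2}\sum_{x\in\Z^d}J(x)\cdot\mathbf f(x/L)\ \Longrightarrow\ \mathcal N\big(0,\sigma\|\Pi\mathbf f\|_2^2\big).\]
\end{repCLT}

Two independent samples $M,M'$ of a dimer state define a permutation $\pi$, which follows $M$ from even points and $M'$ from odd points. By \cite{Eli}, its law has maximal entropy on $\Omega(A_+)$.

\begin{repPerm}
For $d\geq5$, $\;L^{-d/2}\sum_x(\pi(x)-x)\cdot\mathbf f(x/L)\Longrightarrow\mathcal N\big(0,2\sigma\|\Pi\mathbf f\|_2^2\big)$.
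\end{repPerm}

The proofs use the paths formed by two independent matchings. In Section~\ref{S:Ineq} we prove a correlation inequality which shows that a path rarely returns after a long time. This is where $d\geq5$ is needed, and the cases $d=3,4$ are not settled here. In Section~\ref{S:Rewire} we resample sparse blocks, compare a path with a reversible Markov chain, and obtain a diffusive bound for sums along paths. In Section~\ref{S:Limit} we deduce that the spectral density solves a Riccati equation in $z$, up to an integrable error, and we prove the results above.

\section{Preliminaries}

Throughout, $d\geq5$, $\theta\eqdef 1/(2d)$ and $p\eqdef2+\theta$, and $z$ is at most a small constant $z_0$. The positive constants $c,C,\delta$ may change from line to line. They never depend on $z$, and $C$ may depend on an arbitrarily small $\eps>0$. We ignore rounding of large parameters to integers. Put $s(x)\eqdef(-1)^{x_1+\dots+x_d}$. A vertex is \emph{black} if $s(x)=1$ and \emph{white} otherwise, and an edge $bw$ has $b$ black. Paths are self-avoiding, and $|\Gamma|$ is the number of edges of $\Gamma$.

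Let $\T=(\Z/N\Z)^d$ with $N$ even. A \emph{monomer} of a matching is an uncovered vertex. Put $Z(h)\eqdef\sum_M\prod_{v\text{ monomer}}h_v$, and let $\mu_z$ be the probability measure corresponding to $h\equiv z$. Let $R(S)$ be the partition function of $\T\setminus S$ divided by $Z(z)$. Define
\[ m\eqdef R(\{0\}),\qquad G(x,y)\eqdef\sum_{\Gamma:\,x\to y}R(\Gamma)^2,\]
where the sum is over paths. In particular $G(x,x)=m^2$.

\begin{fact}\label{F:HL}\cite{HL,vdB}
For $z>0$, the measure $\mu_z$ and the numbers $R(S)$ converge as $N\to\infty$. Furthermore,
\[ \widetilde G(x,y)\eqdef R(\{x,y\})\mathbf 1[x\neq y]-m^2=-s(x)s(y)G(x,y).\]
\end{fact}

\begin{fact}\label{F:RP}\cite{FILS}
On $\T$, the measures $\mu_z$ and $\mu_z\times\mu_z$ are reflection positive in the hyperplanes bisecting edges. Hence the chessboard estimate holds. That is, tile $\T$ by cubes of side $\ell$, where $2\ell$ divides $N$, and take a reflection-symmetric event depending on the edges that meet a cube. The probability that it occurs in $j$ given cubes is at most $\zeta^j$, where $\zeta^{(N/\ell)^d}$ is the probability that it occurs in all cubes.
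\end{fact}

Let $\P\eqdef\mu_z\times\mu_z$, and let $F\eqdef M+M'$ be the superposition of the two matchings. Its components are \emph{closed} (cycles and double edges) or \emph{open} (paths ending at monomers, possibly single vertices). Direct the edges of $M$ from black to white and those of $M'$ from white to black. This orients each component, and exchanging $M$ and $M'$ on a component reverses it and preserves $\P$. Given that $\gamma$ is a component, $M$ and $M'$ are independent and identically distributed off $\gamma$.

For an antisymmetric function $f$ on directed edges, let $X=J(f)$ be $\sum_{bw\in M}f(b,w)$ minus its mean. Let $I_\gamma$ be the sum of $f$ along $\gamma$. Then
\begin{equation}\label{E:var}
X(M)-X(M')=\sum_\gamma I_\gamma,\qquad \Var X=\frac12\,\E\sum_\gamma I_\gamma^2 .
\end{equation}

\begin{proposition}\label{P:seg}
If $|\Gamma|\geq2$, then $\P(\Gamma\subseteq F)\leq\sum R(\Gamma')^2$, where $\Gamma'$ is obtained from $\Gamma$ by deleting neither, one or both of its endpoints. The component of a given vertex has more than $t$ edges with probability at most $Cz^{-2}e^{-czt}$.
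\end{proposition}

\begin{proof}
Each of the two orientations of $\Gamma$ has probability $R(\Gamma_1)R(\Gamma_2)$, where $\Gamma_1,\Gamma_2$ are the subpaths covered by its odd and by its even edges. The first claim follows from $2xy\leq x^2+y^2$.

Now follow the component of a monomer of $M$. At a vertex $v$, the matching to be queried lives on a subgraph $H$, and the other one on $H\setminus v$. Let $\rho$ be the ratio of the partition functions of $H\setminus v$ and $H$. We stop with probability $z\rho$. If we move to $v'$, which has some probability $q(v')$, we stop there with probability $zq(v')/\rho$. So we stop within two steps with probability at least $z\rho+z(1-z\rho)^2/(2d\rho)\geq cz$. Hence the sum of $z^2R(\Gamma)^2$ over paths of length $t$ from a given vertex is at most $Ce^{-czt}$. Combine this with the first claim.
\end{proof}

These tails are uniform in $N$. We therefore work on $\T$, let $N\to\infty$ before all other limits, and use estimates on $\T$ and on $\Z^d$ interchangeably.

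\section{Correlation Inequalities}\label{S:Ineq}

\subsection{Gaussian Domination}
Let $\mathsf A$ be the adjacency operator of $\Z^d$, and put $\cG_\pm\eqdef(2d\mp\mathsf A)^{-1}$ and $D(k)\eqdef\frac1d\sum_i\cos k_i$. Integrals over $k$ are normalized averages. The Green function $g=\int(1-D^2)^{-1}$ of simple random walk at the origin is less than $1.2$ for $d\geq5$ \cite{Mon}. By Cauchy--Schwarz,
\begin{equation}\label{E:num}
\Lambda\eqdef\int\frac{|D|}{1-|D|}=\int\frac{|D|+D^2}{1-D^2}\leq\sqrt{g(g-1)}+g-1<1 .
\end{equation}
The following is a form of the infrared bound of Salmhofer and Seiler \cite{SalSei}.

\begin{proposition}\label{P:GD}
Let $\Psi(h)\eqdef\lim_N Z(z+h/\sqrt2)Z(z-h/\sqrt2)/Z(z)^2$. For finitely supported real $\xi,\eta$,
\begin{equation}\label{E:GD}
|\Psi(\xi+i\eta)|\leq\exp\big(\tfrac12\langle\xi,\cG_+\xi\rangle+\tfrac12\langle\eta,\cG_-\eta\rangle\big).
\end{equation}
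Furthermore, $c\leq m\leq1$, and
\begin{equation}\label{E:IR}
|\widehat G(k)|\leq\frac1{2d(1-|D(k)|)},\qquad\sum_{|x|\geq r}G(0,x)^2\leq Cr^{-1/2}.
\end{equation}
\end{proposition}

\begin{proof}
The number $Z(h)$ is the coefficient of $\prod_v\psi_v$ in $\exp(\sum_{uv}\psi_u\psi_v+\sum_vh_v\psi_v)$. For $\phi:\T\to\mathbb C$, let $\mathcal Z(\phi)$ be the same coefficient in
\[ \exp\Big(\sum_{uv}(\psi_u-\phi_u)(\psi_v-\phi_v)+\sum_v\big[(z+2d\bar\phi_v)\psi_v-d|\phi_v|^2\big]\Big).\]
Cut $\T$ into two halves, expand the terms crossing the cut, and apply Cauchy--Schwarz. This gives $|\mathcal Z(\phi)|^2\leq\mathcal Z(\phi^+)\mathcal Z(\phi^-)$, where $\phi^\pm$ extends one half of $\phi$ by reflection and conjugation. If $\phi$ equals a constant on black vertices and its conjugate on white ones, then $\mathcal Z(\phi)=Z(z)$. The chessboard argument \cite{FILS} therefore gives $|\mathcal Z(\phi)|\leq Z(z)$ for all $\phi$. With $\phi=\alpha+i\beta$, this reads
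\[ \big|Z\big(z+(2d-\mathsf A)\alpha-i(2d+\mathsf A)\beta\big)\big|\leq Z(z)\exp\big(\tfrac12\langle\alpha,(2d-\mathsf A)\alpha\rangle+\tfrac12\langle\beta,(2d+\mathsf A)\beta\rangle\big).\]
To bring $\xi,\eta$ into the ranges of $2d\mp\mathsf A$, subtract multiples of $1$ and of $s$ of size $O(N^{-d})$. The monomer density converges in probability, so this produces deterministic factors in the limit. They cancel in $\Psi$, and \eqref{E:GD} follows.

Expanding \eqref{E:GD} to second order gives $-\cG_-\leq\widetilde G\leq\cG_+$, and hence the bound on $\widehat G$. It also gives $0\leq\sum_{w\sim0}\widetilde G(0,w)\leq\Lambda$. Since $1=zm+2dm^2+\sum_{w\sim0}\widetilde G(0,w)$, the bounds on $m$ follow from \eqref{E:num}.

Let $\widetilde G(t,q)$ be the Fourier transform of $\widetilde G(0,\cdot)$ on the hyperplane $x_1=t$. Let $\|q\|$ be the distance from $q$ to $\{0,(\pi,\dots,\pi)\}$. By reflection positivity, $\widetilde G(t,q)=\int_{-1}^1\lambda^{t-1}d\nu_q(\lambda)$ for $t\geq1$, with $\nu_q\geq0$. The values of the full Fourier transform at $(0,q)$ and $(\pi,q)$ differ by $4\int(1-\lambda^2)^{-1}d\nu_q$, so this integral is at most $C\|q\|^{-2}$. Thus $|\widetilde G(t,q)|\leq Ct^{-1}\|q\|^{-2}$. Integrating the bound on $\widehat G$ over $k_1$ gives $|\widetilde G(t,q)|\leq C\|q\|^{-1}$. Together these give $|\widetilde G(t,q)|^2\leq Ct^{-3/2}\|q\|^{-7/2}$, which is integrable in $q$ since $d-1\geq4$. Summing over $t$ completes the proof.
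\end{proof}

\subsection{Returns of Paths}
Let $\P^*$ be the law of independent monomer-dimer configurations $M$ on $\T\setminus b$ and $M'$ on $\T\setminus w$, where $bw$ is an edge. In $M+M'$ there is a path from $b$ and a path from $w$, possibly trivial. They are distinct by parity. Add $bw$ to $M$, and exchange the two matchings on the path from $w$. This is a weight-preserving bijection onto the pairs in which $bw\in M$ lies in an open component. Hence
\begin{equation}\label{E:open}
\P(bw\in M,\text{ and its component is open})=R(\{b\})R(\{w\}).
\end{equation}

The next inequality says that a certain matrix has only one positive eigenvalue. Statements of this type are familiar for stable polynomials \cite{BH}. We give a direct proof.

\begin{proposition}\label{P:tree}
For finitely supported $\phi\geq0$ and any edge $bw$,
\[ \sum_{\Gamma\ni bw}R(\Gamma)^2\phi(y)\phi(y')\leq\tfrac14\big(G\phi(b)+G\phi(w)\big)^2,\]
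where $y,y'$ are the endpoints of the undirected path $\Gamma$.
\end{proposition}

\begin{proof}
Let $Q(M)$ be $\sum_{v\text{ monomer}}s(v)\phi(v)$ minus its $\mu_z$-mean. Let $\gamma$ be the component of $bw$. When it is open, let $\alpha,\beta$ be the values of $\phi$ at its ends. The conditional mean $Y$ of $Q(M)+Q(M')$ given $\gamma$ is the same function of $\gamma$ under $\P$ and under $\P^*$. The conditional mean of $Q(M)-Q(M')$ is $\pm(\alpha-\beta)$ under $\P$, or $0$ if $\gamma$ is closed. Under $\P^*$ it is $-(\alpha+\beta)$.

By independence, $\E[Q(M)Q(M');bw\in M]=0$. Condition on $\gamma$ and drop the non-negative contribution of closed components. This gives $\E^*Y^2\leq\E^*(\alpha-\beta)^2$. In the same way, independence under $\P^*$ gives $\Var^*Y=\Var^*(\alpha+\beta)$. Therefore $4\E^*[\alpha\beta]\leq(\E^*[\alpha+\beta])^2$. Finally, $\P^*(\gamma=\Gamma)=(z/m)^2R(\Gamma)^2$, and by Fact~\ref{F:HL},
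\[ \E^*[\alpha+\beta]=\E^*Q(M')-\E^*Q(M)=\frac zm\big(G\phi(b)+G\phi(w)\big).\qedhere\]
\end{proof}

\begin{proposition}\label{P:ret}
Let $B$ be a box of side $L$, and let $d_\gamma$ be the distance along $\gamma$. Then
\begin{gather}
\E\sum_\gamma\sum_{y,y'\in\gamma\cap B}d_\gamma(y,y')\leq CL^{d+4},\label{E:occ}\\
\P(F\text{ contains a path of length}\geq T\text{ with both ends in }B)\leq C(L)\,T^{-1-\theta}.\label{E:ret}
\end{gather}
\end{proposition}

\begin{proof}
Use Propositions~\ref{P:seg} and~\ref{P:tree}, with $\phi$ the indicator of the $1$-neighbourhood of $B$. Summing over all edges bounds the left side of \eqref{E:occ} by $C\|G\phi\|_2^2+CL^d$. By \eqref{E:IR}, this is at most $CL^{d+4}$: use $|\widehat\phi|\leq CL^d$ within $1/L$ of the two singularities, and Parseval's identity elsewhere. A path of length at least $T$ has at least $T/2$ edges at distance more than $cT^{1/d}$ from the centre of $B$. Summing over those edges only, and using the second part of \eqref{E:IR}, gives \eqref{E:ret}.
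\end{proof}

\subsection{Exploring a Component}
We reveal the component $\gamma$ of a vertex $v$ as follows. Query $M$ at $v$, then $M'$ at the partner found, and so on. If a monomer is reached, continue from $v$ in the other direction. Let $\cF_r$ be generated by the first $r$ queries.

\begin{proposition}\label{P:mart}
Let $\Phi$ be any function of a matching and $D_\Phi\eqdef\E[\Phi(M)-\Phi(M')\mid\gamma]$. For $1<q<\infty$ and $r\leq\infty$,
\[ \big\|\E[\Phi(M)\mid\cF_r]-\E\Phi\big\|_q\leq C_q\big\|\E[D_\Phi\mid\cF_r]\big\|_q ,\]
and the same holds for $\Phi(M')$.
\end{proposition}

\begin{proof}
Each query concerns one matching, chosen predictably, so $M$ and $M'$ remain independent. Thus $\E[\Phi(M)\mid\cF_r]$ moves only at queries of $M$, and $\E[\Phi(M')\mid\cF_r]$ only at queries of $M'$. Each of them, minus $\E\Phi$, is therefore a transform of their difference by a bounded predictable sequence. Apply Burkholder's inequality \cite{Bur}.
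\end{proof}

\section{Rewiring and the Diffusive Bound}\label{S:Rewire}

\subsection{Regular Blocks}
We fix constants $\delta_0$, $n/\ell$, $\ell$ and $z_0$, in this order, with $\ell$ even. Tile the lattice by \emph{cubes} of side $\ell$. The \emph{type} of an edge $bw$ is $w-b$. An edge set is \emph{poor} in a cube if, for every $i$, one of the types $\pm e_i$ occurs there fewer than $\delta_0\ell^d$ times.

To \emph{recolour} is to move some edges between $M$ and $M'$ without changing $F$. This may create \emph{defects}, which are vertices whose two edges both point out (sources) or both point in (sinks).

\begin{definition}
A cube is regular if it contains no monomer, and neither $M$ nor $M'$ can be made poor in it by recolouring components which leave the cube, with at most two defects in the cube. A block is a set $x+[-8n,8n]^d$ with $x\in n\Z^d$, and its core is $x+[-n,n]^d$. A block is regular if all cubes meeting it are regular and at least two open components meet its core.
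\end{definition}

\begin{proposition}\label{P:reg}
The probability that some lattice path of diameter at least $r$, starting at a given vertex, avoids the cores of all regular blocks is at most $Ce^{-r^c}$.
\end{proposition}

\begin{proof}
We use the tree embeddings of R\'ath \cite{Rat}. For each $i$ there are at most $C^{2^i}$ sets of $2^i$ lattice points such that every $*$-connected path from the origin of diameter $C6^i$ contains one of them. In each set, at most $2^t$ points lie within distance $c6^t$ of any given one, for every $t$. Apply this to the centres of blocks. Passing to a fixed fraction of the blocks, we may assume that they are far apart and fail to be regular for the same reason. It remains to show that $j$ such blocks all fail with probability at most $\eps_0^j$, where $\eps_0$ is as small as we wish.

\emph{Irregular cubes.} Let $h$ be the entropy of perfect matchings per vertex. The number of monomer-free patterns in a cube is $e^{(h+o(1))\ell^d}$, and $Z(z)\geq e^{(h-o(1))N^d}$ \cite{Ham}. Subdividing the cube shows that two defects do not change the first estimate. The van der Waerden bound \cite{Ego} gives $e^{2h}\geq2d/e$.

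A poor pattern consists of $O(\delta_0\ell^d+\ell^{d-1})$ exceptional edges and a perfect matching of a graph with degrees at most $d$. By Bregman's bound \cite{Bre} and $(d!)^{1/d}<2d/e$, there are at most $e^{(h-c)\ell^d}$ poor patterns when $\delta_0$ is small. A recoloured pair arises from at most $2^{C\ell^{d-1}}$ pairs. So Fact~\ref{F:RP} applies to irregular cubes with $\zeta\leq e^{-c\ell^d}+C(\ell)z$. This suffices, as the number of cubes in a block depends only on $n/\ell$.

\emph{Cores meeting at most one open component.} Let $V$ be the union of the $j$ cores, and let $|\cdot|_V$ count edges inside cores, with multiplicity. Put $\lambda\eqdef\eps/n^2$. Let $\mathsf A_\pm$ be the positive and negative parts of $\mathsf A$, and let $K_\pm$ be the sum of their compressions to the cores. Let $\omega=\xi+i\eta$, where $\xi,\eta$ are independent centred Gaussian vectors with covariances $\lambda K_\pm$.

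The separation of the blocks gives $\|\mathbf 1_V\cG_\pm\mathbf 1_V\|\leq Cn^2$. Also $\tr(K_\pm\cG_\pm)=(\Lambda/2+o(1))|V|$ as $n\to\infty$. Suppose that $|u|\leq1$, and that $u$ is supported on at most two vertices in or adjacent to each core. Integrating \eqref{E:GD} gives
\begin{equation}\label{E:HS}
|\E_\omega\Psi(u+\omega)|\leq C^j\exp\big((\Lambda/2+O(\eps))\lambda|V|\big).
\end{equation}

We now expand the left side. Represent the two partition functions by variables $\psi,\psi'$, and put $\rho,\tau=(\psi\pm\psi')/\sqrt2$. The exponent is $\sum_{xy}(\rho_x\rho_y+\tau_x\tau_y)+\sum_x(\sqrt2z\rho_x+u_x\tau_x)$, and averaging over $\omega$ multiplies $\tau_x\tau_y$ by $1+\lambda$ on edges inside cores. The coefficient of $\psi_x\psi_x'$ in $\rho_x^2,\tau_x^2,\rho_x\tau_x$ is $1,-1,0$ respectively. Hence the coefficient of $\prod_{x\in Y}u_x$ is, up to a sign depending only on $Y$,
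\begin{equation}\label{E:coef}
\sum_\Gamma(1+\lambda)^{|\Gamma|_V}\sum_{\mathcal C}R(\Gamma\cup\mathcal C)^2\prod_{\gamma\in\mathcal C}\frac{(1+\lambda)^{|\gamma|_V}-1}2 .
\end{equation}
Here $\Gamma$ ranges over systems of disjoint paths with endpoint set $Y$, and $\mathcal C$ over disjoint collections of oriented cycles and double edges avoiding $\Gamma$. By Cauchy's estimate, \eqref{E:coef} satisfies the bound \eqref{E:HS}.

Suppose that each core meets at most one open component. From each open component take the segment between its first and last visits to $V$, and discard segments with fewer than three edges. The resulting system $\Gamma$ has at most two endpoints in each core, and
\[ (1+\lambda)^{|\Gamma|_V}\prod_{\gamma\text{ closed}}\Big(1+\frac{(1+\lambda)^{|\gamma|_V}-1}2\Big)\geq(1+\lambda)^{(1/2-C/n)|V|}.\]
Expand the product, take expectations, and sum over $\Gamma$. As in Proposition~\ref{P:seg}, each orientation of $\Gamma$ contributes $R(\Gamma_1\cup\mathcal C)R(\Gamma_2\cup\mathcal C)$, which is at most the mean of the two squares. So the result is at most $(Cn^{2d})^j$ times the bound \eqref{E:HS}. Since $\Lambda<1$, for small $\eps$ our event has probability at most $(Cn^{2d}e^{-cn^{d-2}})^j$.
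\end{proof}

\subsection{Mixing Ports}
Fix a length $W_0$ and a monomer-free block. A \emph{short arc} is a path of $F$ of length at most $W_0$ which leaves the block and first returns to it at its last vertex. A \emph{port} is a single edge of $F$ which leaves the block and is not on a short arc. A \emph{filling} is a choice of edge multiplicities inside the block which, together with the given edges leaving it, gives every vertex of the block degree two. A filling and the short arcs join the ports in pairs, by paths that we call \emph{strands}.

\begin{definition}
Join two ports if some filling pairs them. A port is mixing if its component in this graph is not bipartite.
\end{definition}

\begin{proposition}\label{P:mix}
In a regular block, the ports of every strand meeting the core are mixing.
\end{proposition}

\begin{proof}
We may assume that the block is centred at the origin. Write $Q_r\eqdef[-r,r]^d$.

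\emph{Step 1: a junction.} Identify a perfect matching with the permutation $x\mapsto M(x)+e_1$ of the black vertices. Its allowed steps include $0$, $\mathsf a=e_1+e_2$, $\mathsf b=2e_1$ and $\mathsf c=e_1+e_3$. A bi-infinite directed path with these steps defines a permutation which fixes all other points. Consider two paths which arrive at $\mathsf c$ and at $\mathsf a$ respectively by infinitely many steps $\mathsf b$, follow the words
\[ (\mathsf{ca},\mathsf{ac}),\qquad(\mathsf{aa},\mathsf{bcc})\qquad\text{or}\qquad(\mathsf{ac},\mathsf{ca}),\]
and continue by steps $\mathsf b$. In the first two cases the paths are disjoint, and their outgoing tails are exchanged. In the third they share one point, so the superposition of the two matchings joins the incoming tails to each other. Let $U$ be the union of the pairs $\{x,x-e_1\}$ over black $x\in Q_9$. We have found a superposition in which exactly four edges leave $U$, and all three pairings of these edges can be realized inside $U$. Recolour the first superposition so that it has two sources in $U$, and call the result the \emph{junction}. Its four edges point out of $U$.

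\emph{Step 2: patching.} This step uses Hall's theorem, as does the patching theorem of \cite{CSW}. The \emph{charge} of an edge set is $\sum_vs(v)(\deg v-1)$. A source adds $1$ to the charge of $M$ and $-1$ to that of $M'$. Let $P$ be an edge set which is poor in no cube of the block, and has degree one in the block except at two vertices of the core. Let $P'$ be a perfect matching of $\Z^d$ or one of the two edge sets of the junction, with the same charge as $P$. We claim that some edge set agrees with $P$ on edges leaving the block, agrees with $P'$ on edges meeting $U$, and has degree one at all other vertices of the block.

Let $H$ be the block with $U$ and the endpoints of prescribed edges removed. It has equally many vertices of each colour. Inside $H$, the set $P$ has degree one except at $O(1)$ vertices of $Q_{n+1}$. Suppose that $H$ has no perfect matching. Then there is a connected $S\subseteq H$ which has more black than white vertices and contains the $H$-neighbours of its black vertices. Counting degrees shows that $S$ meets $Q_{n+1}$ and that only $O(1)$ edges of $P$ leave $S$. The set $S$ reaches the boundary of the block, since otherwise $P'$ would match its black vertices into its white ones. With the colours exchanged, the same holds for a component of $H\setminus S$.

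Let $\chi$ be a function with $0\leq\chi\leq 1$, supported in $Q_{7n}$. Let $u$ be a bounded edge function whose degrees differ from one by $O(1)$ in total. Summing by vertices,
\begin{equation}\label{E:flux}
\sum_{bw}(u-\mathbf 1_P)(bw)\,\big[(\chi\mathbf 1_S)(w)-(\chi\mathbf 1_S)(b)\big]=O(1).
\end{equation}
All but $O(1)$ edges of the edge boundary $\partial S$ in $Q_{7n}$ have their white end in $S$. Take $u=1/(2d)$, and let $\chi$ be the indicator of a box $Q$. We get $|\partial S\cap Q|\leq C|S\cap\partial Q|+C$, where $\partial Q$ denotes the two layers of vertices along the boundary of $Q$. The same holds for $S^c$. In particular $|\partial S\cap Q_{7n}|\leq Cn^{d-1}$.

Let $V(r)\geq r$ be the volume of $S$ in the box of radius $r$ around a point of $S\cap Q_{n+1}$. The isoperimetric inequality gives $V(r)^{1-1/d}\leq C(V(r+1)-V(r-1))+C$, so $V(n)\geq cn^d$. Likewise $|S^c\cap Q_{3n}|\geq cn^d$. The isoperimetric inequality in a box now gives $|\partial S\cap Q_{3n}|\geq cn^{d-1}$.

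Next, let $u$ be the average of the translates of $\mathbf 1_P$ by the black vectors in $Q_{3\ell}$. Near every point there is a direction $i$ such that $u\geq c\delta_0$ on the edges in that direction. Away from $U$, a unit square has equally many edges of $\partial S$ in its two directions. Hence the sum of $u$ over $\partial S\cap Q_{4n}$ is at least $c\delta_0n^{d-1}$. Choose $\chi$ equal to $1$ on $Q_{4n}$ and supported in $Q_{6n}$, with first and second differences $O(n^{-1})$ and $O(n^{-2})$. By \eqref{E:flux},
\[ c\delta_0n^{d-1}\leq C+\Big|\sum_{bw}(u-\mathbf 1_P)(bw)\,\mathbf 1_S(b)\big(\chi(w)-\chi(b)\big)\Big|\leq C\ell n^{d-2}.\]
For the last inequality, move the averaging onto $\mathbf 1_S\nabla\chi$, whose total variation is $O(n^{d-2})$. This is a contradiction when $n/\ell$ is large, and the claim follows.

\emph{Step 3: conclusion.} Let $\mathcal K$ be the component containing the ports of the given strand. It has equally many ports pointing in and out. Suppose that another strand meets the core and has its ports outside $\mathcal K$. Recolour so as to create, in the core, a source on the first strand and a sink on the second. Step 2, applied to both colours, removes the defects without changing the orientations of the ports. The new filling pairs the ports of $\mathcal K$ among themselves, incoming with outgoing. But $\mathcal K$ now has two more outgoing than incoming ports, a contradiction.

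Thus all strands meeting the core have their ports in $\mathcal K$. By regularity there are at least two. Create a source on each of two of them, and use Step 2 to replace these sources by the junction. The four paths leaving $U$ cannot return to it, so they end at four ports. By Step 1 these ports form a complete graph. Their component is the only unbalanced one, so it is $\mathcal K$.
\end{proof}

\subsection{The Diffusive Bound}

\begin{definition}
An odd observable of range $r$ is a function $g$ on directed lattice paths with $2r+1$ edges, with $|g|\leq1$, which changes sign under reversal. Let $\mathsf v(g)$ be the number of edges which occur as middle edges of paths in its support.
\end{definition}

For a directed single edge $e$ of $F$, let $g(e)$ be the value of $g$ on the path of $F$ centred at $e$, or $0$ if there is no such path. Let $e=e_0,e_1,\dots$ be the successive edges of its component, stopped at the end of the component or after one turn. Define
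\[ S_T(e)\eqdef\max_{t\leq T}\Big|\sum_{i<t}g(e_i)\Big|,\qquad\cS(T)\eqdef\E\sum_eS_T(e)^p,\]
where each edge is taken in both directions. By H\"older's inequality, $\cS(T)\leq C\mathsf v(g)T^p$.

\begin{theorem}\label{th:Diff}
If $g$ has range $0$, then $\cS(T)\leq C\mathsf v(g)T^{p/2+\eps}$. If $g$ has range at most $\sqrt T$, then $\cS(T)\leq C\mathsf v(g)T^{p-\delta}$.
\end{theorem}

\begin{proof}
Put $K\eqdef T^{\theta/10}$, $W\eqdef T^{1+\eps}/K$ and $W_0\eqdef T/K^3$. We show that if $g$ has range $r\leq W_0$, then
\begin{equation}\label{E:rec}
\cS(T)\leq CT^{O(\eps)}\big(K^{p/2}\cS(W)+K^p\cS(W_0)\big)+C\mathsf v(g)T^{p/2}.
\end{equation}
Inserting the trivial bound gives the second claim. For the first, let $\beta\leq p$ be the growth exponent of the supremum of $\cS(T)/\mathsf v(g)$ over $z$ and $g$ of range $0$. With $a=\theta/10$, \eqref{E:rec} gives $\beta\leq\max\{ap/2+(1-a)\beta,\ ap+(1-3a)\beta,\ p/2\}$, so $\beta\leq p/2$.

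\emph{Step 1: independent blocks.} Mark each block independently with probability $K/T$. Two blocks are \emph{linked} if their $2$-neighbourhoods intersect or are joined by a path of $F$ of length at most $W_0$. A block is \emph{active} if it is marked, monomer-free, and linked to no other marked block. A shortest link from a marked block to the other marked blocks avoids all their interiors. So changing the fillings of active blocks changes neither the set of active blocks nor their ports.

Condition on the marks and on $F$ outside the active blocks. The fillings have joint weight $2^{\#\text{cycles}}$, and only cycles through ports couple different blocks. We remove this coupling by the colouring device of Chayes and Machta \cite{CM}. Select each cycle through a port with probability $1/2$. Reveal the selected cycles, and reveal and deactivate the blocks that they meet. An unselected cycle through a port now has weight one. Hence the fillings of the remaining active blocks are independent.

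Let $\mathsf P(x,y)$ be the probability that the ports $x,y$ are paired. The matrix $\mathsf P$ is symmetric, stochastic and block diagonal, with finitely many possible blocks. On mixing ports it does not have the eigenvalue $-1$. So there $(I+\mathsf P)^{-1}$ has norm at most $C$ on $\ell^p$.

\emph{Step 2: bad edges.} Call an edge of $F$ \emph{good} if, within $2T$ steps of it along its component:
\begin{itemize}
\item[(a)] no marked block that is met contains both ends of a path of $F$ longer than $W_0$;
\item[(b)] every stretch of $W$ steps meets at most $T^{2\eps}$ marked blocks;
\item[(c)] every stretch of $W$ steps leaves an active block through a mixing port.
\end{itemize}
By \eqref{E:ret} and translation invariance, (a) fails with probability at most $CKW_0^{-1-\theta}\leq CT^{-1-\theta/2}$. When (a) holds, none of the blocks met was deactivated. The probability that (b) fails is smaller than any power of $T$.

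The same is true for (c), when (a) holds. Indeed, by Proposition~\ref{P:reg} we may assume that the first half of each stretch meets at least $cWT^{-\eps/2}$ regular cores. For any fixed $j$, at least $j$ of these blocks are marked, except with negligible probability. If none of them is active, we find between $j$ and $2j$ marked blocks which form linked clusters of size at least two, each meeting the stretch. A block is linked to at most $CW_0$ others. So clusters of size $i$ contribute a factor $C_iT^\eps K^{-2(i-1)}\leq C_iK^{-i/2}$ to the union bound, and the probability is $O(K^{-j/2})$. Finally, Proposition~\ref{P:mix} shows that the stretch leaves an active regular block through a mixing port.

Consider the edges $e$ such that every edge among $e_0,\dots,e_{T-1}$ on which $g$ is non-zero is bad. Their contribution to $\cS(T)$ is at most $C\mathsf v(g)T^pT^{-1-\theta/2}=C\mathsf v(g)T^{p/2}$. For all other $e$, conditions (a)--(c) hold along the next $T$ steps.

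\emph{Step 3: a reversible chain.} From a port $x$, follow $F$ outwards to the next port. If this takes at most $W$ steps, call the path a \emph{leg}, and let $\Delta(x)$ be the sum of $g$ over its edges at distance more than $r$ from its ends. Otherwise put $\Delta(x)=0$. The marks are independent of $F$, so
\begin{equation}\label{E:Delta}
\E\sum_x|\Delta(x)|^p\leq C(K/T)\,\cS(W).
\end{equation}

An \emph{excursion} starts at a mixing port, and alternates legs and independent $\mathsf P$-steps until a leg ends at a mixing port. Its increment $\Xi$ is the sum of the $\Delta$'s. If this cannot be completed within $T^{2\eps}$ legs, replace the excursion by a trivial one, which ends at its starting port and has $\Xi=0$. An excursion and its reversal have equal probabilities and opposite increments. The transitions are doubly substochastic, so $\sum_x\E_x|\Xi|^p\leq T^{O(\eps)}\sum_x|\Delta(x)|^p$.

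Now alternate excursions, from $x_i$ to $y_i$ with increments $\Xi_i$, and $\mathsf P$-steps from $y_i$ to $x_{i+1}$. Under counting measure on $x_1$, this chain is stationary and invariant under reversal. We use the forward-backward martingale decomposition of Lyons and Zheng \cite{LZ}, in the discrete form of \cite{NPSS}. Put $\phi(x)\eqdef\E_x\Xi$ and $\psi\eqdef(I+\mathsf P)^{-1}\phi$. Then
\begin{align*}
2\Xi_i+\phi(x_{i+1})-\phi(x_i)={}&\big[\Xi_i-\phi(x_i)\big]+\big[\psi(x_{i+1})-\mathsf P\psi(y_i)\big]\\
&+\big[\Xi_i+\phi(y_i)\big]-\big[\psi(y_i)-\mathsf P\psi(x_{i+1})\big].
\end{align*}
The first two brackets are martingale differences, and the last two are martingale differences in reversed time. By the inequalities of Doob and Burkholder,
\begin{equation}\label{E:LZ}
\sum_x\E_x\max_{j\leq KT^{2\eps}}\Big|\sum_{i\leq j}\Xi_i\Big|^p\leq CT^{O(\eps)}K^{p/2}\sum_x|\Delta(x)|^p .
\end{equation}

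\emph{Step 4: comparison.} By Step 1, the path of $F$ leaving a mixing port can be coupled with this chain until it revisits an active block or an excursion is not completed. Under (a)--(c), neither happens before the last mixing port of the segment. A partial sum starting at $e$ splits into the following parts.
\begin{itemize}
\item The part before the first mixing port contributes at most $C\cS(W)$.
\item The part after the last mixing port contributes at most $CK\cS(W)$, since a port serves at most $T$ edges $e$.
\item The increments $\Xi_i$ contribute at most $CT^{O(\eps)}K^{p/2}\cS(W)$. This follows from \eqref{E:Delta} and \eqref{E:LZ}, since a port is the first one for at most $W$ edges $e$.
\item What remains consists of at most $KT^{2\eps}$ stretches of length $O(W_0)$, each passing through a port. By H\"older's inequality they contribute at most $CT^{O(\eps)}K^p\cS(W_0)$.
\end{itemize}
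This proves \eqref{E:rec}.
\end{proof}

\section{The Scaling Limit}\label{S:Limit}

\subsection{A Riccati Equation}

\begin{proposition}\label{P:Ric}
Let $f=f_0+\nabla\phi$ on $\T$, where $|f_0|\leq1$ and $|\phi|\leq z^{-1/2}$, and let $X=J(f)$. Then
\[ \Big(1+\frac z{4dm}\Big)\frac{\partial}{\partial z}\Var X=\frac1{mz^2}\sum_v\Cov\big(\mathbf 1[v\text{ is a monomer}],X\big)^2+O(z^{\delta-1}N^d).\]
\end{proposition}

\begin{proof}
Let $\gamma$ be the component of a uniformly chosen root, and write $I=I_\gamma$. All norms include the average over the root. Put $\Sigma\eqdef X(M)+X(M')$ and $Y\eqdef\E[\Sigma\mid\gamma]$. In the notation of Proposition~\ref{P:mart}, $D_X=I$ and $D_{X^2}=YI$. The sum of $\nabla\phi$ along $\gamma$ is at most $2z^{-1/2}$, and it vanishes if $\gamma$ is closed. Theorem~\ref{th:Diff} with $T=z^{-1-\eps}$, together with Propositions~\ref{P:seg} and~\ref{P:mart}, gives
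\begin{equation}\label{E:mom}
\|I\|_p+\|Y\|_p\leq Cz^{-1/2-\eps}.
\end{equation}

\emph{Step 1: the start of the path carries little information.} Put $T=z^{-1/4}$ and $r=\sqrt T$. Let $D$ be $I$ or $YI$, so that $D$ changes sign when $\gamma$ is replaced by its reversal $\bar\gamma$. Let $\xi_v(\gamma)$ be the sign of $\E[D\mid\cF_r]$ when the root is $v$. Averaging over the root and the orientation,
\[ \|\E[D\mid\cF_r]\|_1=\E[\Theta D],\qquad\Theta\eqdef\frac1{2\,\#\gamma}\sum_{v\in\gamma}\big(\xi_v(\gamma)-\xi_v(\bar\gamma)\big),\]
where $\#\gamma$ is the number of vertices. Clearly $|\Theta|\leq1$. Apart from $O(r)$ terms at the ends of an open component, $\Theta$ is the average along $\gamma$ of an odd observable of range $r$. So $|\Theta|$ is at most the average of $S_T/T$ along $\gamma$ if $\gamma$ is a cycle longer than $T$. If $\gamma$ is open, the same holds with an error $O(T/\#\gamma)$. The root lies on an open component shorter than $z^{-1/2}$ with probability at most $Cz^{1/2}$, since monomers have density at most $z$.

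By Theorem~\ref{th:Diff}, the expectation of $|\Theta|$ off the closed components of length at most $T$ is therefore $O(z^\delta)$. On those components $|I|\leq T$. H\"older's inequality and \eqref{E:mom} give
\[ \|\E[I\mid\cF_r]\|_1\leq Cz^{\delta-1/2},\qquad\|\E[YI\mid\cF_r]\|_1\leq Cz^{\delta-1}.\]
By interpolation with \eqref{E:mom}, and with a smaller $\delta$, the first bound holds in $L^2$ and the second in some $L^q$ with $q>1$. Apply Proposition~\ref{P:mart} to $X$ and $X^2$, and recall that $M,M'$ are independent given $\cF_r$. We obtain
\begin{equation}\label{E:loc}
\|\E[\Sigma\mid\cF_r]\|_2^2+\|\E[\Sigma^2\mid\cF_r]-\E\Sigma^2\|_1\leq Cz^{\delta-1}.
\end{equation}
With $r=\infty$, the same proposition and \eqref{E:mom} give
\begin{equation}\label{E:glob}
\|\E[\Sigma^2\mid\gamma]-\E\Sigma^2\|_{p/2}\leq Cz^{-1-\eps}.
\end{equation}

\emph{Step 2: differentiation.} Tilt both matchings by $e^{tX}$. Let $u(v)$ and $u'(v)$ be the first and second derivatives of $\log R_t(\{v\})$ at $t=0$. Since $\partial_z\log Z_t=\sum_vR_t(\{v\})$,
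\begin{equation}\label{E:dz}
\partial_z\Var X=m\sum_v\big(u(v)^2+u'(v)\big),\qquad u(v)=\frac{\Cov(\mathbf 1[v\text{ is a monomer}],X)}{zm}.
\end{equation}
Let $\mathcal O_{bw}$ be the event in \eqref{E:open}, and let $\mathcal C_b$ be the event that the component of $b$ is closed. The tilted form of \eqref{E:open} is $\P_t(\mathcal O_{bw})=e^{tf(b,w)}R_t(\{b\})R_t(\{w\})$. Also,
\[ \sum_{w\sim b}\P_t(\mathcal O_{bw})+\P_t(\mathcal C_b)+zR_t(\{b\})=1.\]
Differentiate twice and sum over $b$. A matching of $\T$ has equally many black and white monomers, so
\[ 2dm^2\sum_vu'(v)+\frac z2\,\partial_z\Var X=-\frac1{m^2}\sum_{bw}\E[\Sigma;\mathcal O_{bw}]^2-\sum_b\Cov(\mathbf 1_{\mathcal C_b},\Sigma^2).\]
With root $b$, the events $\mathcal O_{bw}$ and $\mathcal C_b$ differ from $\cF_r$-measurable events only when $\gamma$ is a cycle longer than $r$. By \eqref{E:ret} this has probability at most $C/r$. So \eqref{E:mom}--\eqref{E:glob} and H\"older's inequality show that the right side is $O(z^{\delta-1}N^d)$. Substitute this in \eqref{E:dz} and use $m\geq c$.
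\end{proof}

\subsection{The Covariance}
Define
\[ \widehat C_z(k)_{ij}\eqdef\sum_x\Cov_{\mu_z}(J_i(0),J_j(x))\,e^{\mathrm i k\cdot(x+e_j/2-e_i/2)},\qquad\kappa_i\eqdef2\sin(k_i/2).\]
By the lattice symmetries, this matrix is real and symmetric, and $\widehat C_z(0)=\sigma(z)I$ for a scalar $\sigma(z)$.

\begin{theorem}\label{th:Cov}
There are $\sigma,\delta>0$, depending only on $d$, such that in every dimer state $J$ has a bounded spectral density $\widehat C$, and as $k\to0$,
\[ \widehat C_{ij}(k)=\sigma\Big(\delta_{ij}-\frac{k_ik_j}{|k|^2}\Big)+O(|k|^\delta).\]
\end{theorem}

\begin{proof}
For $\xi\in\R^d$, apply Proposition~\ref{P:Ric} to $f(x,x+e_i)=\xi_i\cos(k\cdot(x+e_i/2))$. When $\xi=\kappa$, this is the gradient of $\sin(k\cdot x)$. Integrate in $z$ and let $N\to\infty$. We find that $\widehat C_z(k)$ is locally Lipschitz in $z$, and that for almost every $z$,
\begin{equation}\label{E:Ric}
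\partial_z\langle\xi,\widehat C_z\xi\rangle=\beta(z)\langle\kappa,\widehat C_z\xi\rangle^2+O\big(z^{\delta-1}\|\xi\|_z^2\big).
\end{equation}
Here $cz^{-2}\leq\beta(z)\leq Cz^{-2}$ and $\|\xi\|_z\eqdef\min_t(|\xi-t\kappa|+z^{1/2}|t|)$.

The first term is non-negative and the error is integrable at $0$. Hence $\widehat C_z(k)$ is uniformly bounded and has a limit $\widehat C(k)$ as $z\to0$. By dominated convergence, $\widehat C$ is the spectral density in every dimer state. At $k=0$ we get $\sigma(z)=\sigma+O(z^\delta)$.

Let $k\neq0$ be small, and put $a(z)\eqdef\langle\kappa,\widehat C_z\kappa\rangle$. This is the spectral density of the divergence of $J$, so $a(z)=zm-z^2\widehat G(k)$ by Fact~\ref{F:HL}. By \eqref{E:IR}, $a(z)\geq cz$ for $z\leq c|k|^2$. For larger $z$, \eqref{E:Ric} gives $a(z)\geq(c-Cz^\delta)|k|^2$. After decreasing $z_0$,
\begin{equation}\label{E:a}
a(z)\geq c\min\{z,|k|^2\}.
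\end{equation}
Letting $k\to0$ shows that $\sigma(z)\geq c$, so $\sigma>0$.

Fix a unit vector $\xi$ and define
\[ \varphi(z)\eqdef\min_t\langle\xi+t\kappa,\widehat C_z(\xi+t\kappa)\rangle=\langle\xi,\widehat C_z\xi\rangle-\frac{\langle\kappa,\widehat C_z\xi\rangle^2}{a(z)}.\]
The minimizer satisfies $|t|\leq Ca(z)^{-1/2}$, so $\|\xi+t\kappa\|_z\leq C$ by \eqref{E:a}. At the minimizer, the first term on the right of \eqref{E:Ric} vanishes. Therefore $|\varphi'(z)|\leq Cz^{\delta-1}$.

By \eqref{E:Ric}, the function $z^{-2}\langle\kappa,\widehat C_z\xi\rangle^2$ is integrable at $0$. So $\langle\kappa,\widehat C_z\xi\rangle^2/z\to0$ along some sequence $z\to0$, and \eqref{E:a} gives $\varphi(0+)=\langle\xi,\widehat C\xi\rangle$. On the other hand, \eqref{E:var} and Proposition~\ref{P:seg} give $|\widehat C_z(k)-\widehat C_z(0)|\leq|k|z^{-C}$. Taking $z$ to be a small power of $|k|$, we conclude that
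\[ \langle\xi,\widehat C(k)\xi\rangle=\sigma\min_t|\xi+t\kappa|^2+O(|k|^\delta).\]
Since $\kappa=k+O(|k|^3)$, the theorem follows.
\end{proof}

\subsection{The Central Limit Theorem}

\begin{theorem}\label{th:CLT}
Let $\mathbf f\in C_c^\infty(\R^d,\R^d)$. In every dimer state, as $L\to\infty$,
\[ L^{-d/2}\sum_{x\in\Z^d}J(x)\cdot\mathbf f(x/L)\ \Longrightarrow\ \mathcal N\big(0,\sigma\|\Pi\mathbf f\|_2^2\big).\]
\end{theorem}

\begin{proof}
The sum is $X=J(f)$, where $f$ is supported on the edges of a box $B$ of side $O(L)$. We may assume $|f|\leq1$. By Theorem~\ref{th:Cov}, $L^{-d}\Var X\to\sigma\|\Pi\mathbf f\|_2^2$ in a dimer state. We prove normal approximation under $\mu_z$, uniformly in $z$. Since $X$ depends on finitely many edges, it passes to the limit $z\to0$.

Let $o_\gamma$ be the number of vertices of $\gamma$ in $B$, so that $|I_\gamma|\leq o_\gamma$. Sums below are over components meeting $B$. By the uniform bound on $\widehat C_z$ and by \eqref{E:occ},
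\begin{equation}\label{E:two}
\E\sum I_\gamma^2\leq CL^d,\qquad\E\sum o_\gamma^3\leq CL^{d+4}.
\end{equation}

\emph{Step 1: no component dominates.} We claim that for each $\eta>0$ there is $\delta>0$ with
\begin{equation}\label{E:Lind}
\E\sum I_\gamma^2\,\mathbf 1\big[|I_\gamma|>L^{2+\eta}\big]\leq CL^{d-\delta}.
\end{equation}
Put $T=L^{4+\eta}$. Choose $y\in\gamma\cap B$ minimizing the number $o'_\gamma$ of vertices of $\gamma\cap B$ at $\gamma$-distance more than $T$ from $y$. The inner sum in \eqref{E:occ} is at least $To_\gamma o'_\gamma$, so $\E\sum(o'_\gamma)^2\leq CL^{d-\eta}$. Let $I'_\gamma$ be the part of $I_\gamma$ within $T$ steps of $y$, so that $|I_\gamma-I'_\gamma|\leq2o'_\gamma$.

Group the components according to the dyadic size $T'$ of $\min\{|\gamma|,T\}$. There are at least $cT'$ edges $e$ for which $|I'_\gamma|\leq C(S_{CT'}(e)+S_{CT'}(\bar e))$, where $\bar e$ is the reversed edge. Theorem~\ref{th:Diff} gives $\E\sum|I'_\gamma|^p\leq CL^dT^{\theta/2+\eps}$. So the left side of \eqref{E:Lind} is at most $CL^{d-\eta}+CL^{d-(2+\eta)\theta}T^{\theta/2+\eps}$, which proves the claim.

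Put $\lambda\eqdef L^{-d/2}$ and $\omega_\gamma\eqdef\min\{1,\lambda|I_\gamma|\}$. Since $d/2>9/4$, the case $\eta=1/4$ gives a fixed $\delta_1>0$ such that
\begin{equation}\label{E:om}
\E\sum\omega_\gamma^3\leq\lambda^2\,\E\sum I_\gamma^2\omega_\gamma\leq CL^{-3\delta_1}.
\end{equation}

\emph{Step 2: the characteristic function.} We follow the differential equation approach of Stein and Tikhomirov \cite{Tik}. Let $\Phi=e^{\mathrm it\lambda X}$, with $t$ in a bounded interval, and put $\Delta_\gamma\eqdef\E[\Phi(M)\mid\gamma]-\E\Phi$. Given $\gamma$, the variable $X(M')$ has the law of $X(M)-I_\gamma$. Hence $D_\Phi=(1-e^{-\mathrm it\lambda I_\gamma})\E[\Phi(M)\mid\gamma]$. By \eqref{E:var},
\begin{equation}\label{E:Stein}
\lambda\E[X\Phi]=\frac\lambda2\,\E\sum I_\gamma D_\Phi=\mathrm it\lambda^2\Var X\cdot\E\Phi+O\Big(\lambda^2\,\E\sum I_\gamma^2\big(\omega_\gamma+|\Delta_\gamma|\big)\Big).
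\end{equation}

We have $|D_\Phi|\leq C\omega_\gamma$. Sum the square of Proposition~\ref{P:mart}, with $q=2$, over the roots in $B$. By H\"older's inequality, \eqref{E:two} and \eqref{E:om},
\[ \E\sum o_\gamma|\Delta_\gamma|^2\leq C\,\E\sum o_\gamma\omega_\gamma^2\leq CL^{(d+4)/3-2\delta_1}\leq CL^{d-2-2\delta_1}.\]
If $|I_\gamma|\leq L^{2+\delta_1}$, then $I_\gamma^2\leq L^{2+\delta_1}o_\gamma$. By Cauchy--Schwarz, these components contribute at most $CL^{d/2}L^{(d-\delta_1)/2}$ to $\E\sum I_\gamma^2|\Delta_\gamma|$. The other components are controlled by \eqref{E:Lind}. Thus the error in \eqref{E:Stein} is $O(L^{-\delta})$.

The function $\chi(t)=\E e^{\mathrm it\lambda X}$ therefore satisfies $\chi'(t)=-t\lambda^2\Var X\cdot\chi(t)+O(L^{-\delta})$. It follows that $\chi(t)=\exp(-t^2\lambda^2\Var X/2)+O(L^{-\delta})$.
\end{proof}

\begin{corollary}\label{cor:Perm}
Let $\pi\in\Omega(A_+)$ be formed from two independent samples of a dimer state. Then
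\[ L^{-d/2}\sum_x(\pi(x)-x)\cdot\mathbf f(x/L)\Longrightarrow\mathcal N\big(0,2\sigma\|\Pi\mathbf f\|_2^2\big).\]
\end{corollary}

\begin{proof}
The sum is $J(f_1)$ evaluated at $M$, minus $J(f_2)$ evaluated at $M'$. Here $f_1$ and $f_2$ differ from the function $f$ of the previous proof by $O(1/L)$ on $O(L^d)$ edges. These differences are negligible because $\widehat C$ is bounded. Apply Theorem~\ref{th:CLT} to each matching.
\end{proof}

\section{Further questions and comments}

\begin{enumerate}
\item Convergence of the field: By linearity, Theorem~\ref{th:CLT} gives joint convergence for finitely many test functions. The bound on $\widehat C$ gives tightness in $H^{-s}_{\mathrm{loc}}$ for $s>d/2$, so the rescaled current converges in that space.
\item Dimensions three and four: The exponent in \eqref{E:ret} must exceed one, and we expect this to fail for $d\leq4$. Can Theorem~\ref{th:Diff} be proved by showing that long returns are rare along every path, and not only on average? For $d=3$ one also needs a substitute for \eqref{E:num}.
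\item Other restricting sets: Propositions~\ref{P:tree} and~\ref{P:mart} do not use reflection positivity. Does Corollary~\ref{cor:Perm} extend, with $\sigma$ replaced by a matrix, to other systems $\Omega(A)$ and to states with non-zero mean displacement?
\end{enumerate}

\begin{thebibliography}{99}
\bibitem{vdB} J. van den Berg, \emph{On the absence of phase transition in the monomer-dimer model}, in Perplexing Problems in Probability, Birkh\"auser, 1999.
\bibitem{BH} P. Br\"and\'en and J. Huh, \emph{Lorentzian polynomials}, Ann. of Math. 192 (2020).
\bibitem{Bre} L. M. Bregman, \emph{Some properties of nonnegative matrices and their permanents}, Soviet Math. Dokl. 14 (1973).
\bibitem{Bur} D. L. Burkholder, \emph{Martingale transforms}, Ann. Math. Statist. 37 (1966).
\bibitem{CSW} N. Chandgotia, S. Sheffield and C. Wolfram, \emph{Large deviations for the 3D dimer model}, arXiv:2304.08468.
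\bibitem{CM} L. Chayes and J. Machta, \emph{Graphical representations and cluster algorithms II}, Physica A 254 (1998).
\bibitem{Ego} G. P. Egorychev, \emph{The solution of van der Waerden's problem for permanents}, Adv. Math. 42 (1981).
\bibitem{Eli} D. Elimelech, \emph{Permutations with restricted movement}, arXiv:2001.00274.
\bibitem{FILS} J. Fr\"ohlich, R. Israel, E. H. Lieb and B. Simon, \emph{Phase transitions and reflection positivity I}, Comm. Math. Phys. 62 (1978).
\bibitem{GRT} A. Giuliani, B. Renzi and F. Toninelli, \emph{Weakly nonplanar dimers}, Probab. Math. Phys. 4 (2023).
\bibitem{Ham} J. M. Hammersley, \emph{Existence theorems and Monte Carlo methods for the monomer-dimer problem}, in Research Papers in Statistics, Wiley, 1966.
\bibitem{HL} O. J. Heilmann and E. H. Lieb, \emph{Theory of monomer-dimer systems}, Comm. Math. Phys. 25 (1972).
\bibitem{HKMS} D. A. Huse, W. Krauth, R. Moessner and S. L. Sondhi, \emph{Coulomb and liquid dimer models in three dimensions}, Phys. Rev. Lett. 91 (2003).
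\bibitem{Ken} R. Kenyon, \emph{Dominos and the Gaussian free field}, Ann. Probab. 29 (2001).
\bibitem{KTW} A. Klippel, L. Taggi and W. Wu, \emph{Dimer model and random lattice permutations with general weights}, arXiv:2609.29671.
\bibitem{LZ} T. Lyons and W. Zheng, \emph{A crossing estimate for the canonical process on a Dirichlet space and a tightness result}, Ast\'erisque 157--158 (1988).
\bibitem{Mon} E. W. Montroll, \emph{Random walks in multidimensional spaces, especially on periodic lattices}, J. Soc. Indust. Appl. Math. 4 (1956).
\bibitem{NPSS} A. Naor, Y. Peres, O. Schramm and S. Sheffield, \emph{Markov chains in smooth Banach spaces and Gromov-hyperbolic metric spaces}, Duke Math. J. 134 (2006).
\bibitem{QuiTag} A. Quitmann and L. Taggi, \emph{Macroscopic loops in the Bose gas, Spin $O(N)$ and related models}, Comm. Math. Phys. 400 (2023).
\bibitem{Rat} B. R\'ath, \emph{A short proof of the phase transition for the vacant set of random interlacements}, Electron. Commun. Probab. 20 (2015).
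\bibitem{SalSei} M. Salmhofer and E. Seiler, \emph{Proof of chiral symmetry breaking in strongly coupled lattice gauge theory}, Comm. Math. Phys. 139 (1991).
\bibitem{SchStr} K. Schmidt and G. Strasser, \emph{Permutations of $\Z^d$ with restricted movement}, arXiv:1510.01068.
\bibitem{Tag} L. Taggi, \emph{Uniformly positive correlations in the dimer model and macroscopic interacting self-avoiding walk in $\Z^d$, $d\geq3$}, Comm. Pure Appl. Math. 75 (2022).
\bibitem{Tik} A. N. Tikhomirov, \emph{On the convergence rate in the central limit theorem for weakly dependent random variables}, Theory Probab. Appl. 25 (1980).
\end{thebibliography}

\end{document}
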